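\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Def}{Definition}
\newtheorem{Ex}{Example}
\newcommand{\pf}{\noindent{\it Proof:\ \ }}
\newcommand{\qed}{\hfill$\square$\medskip}
\numberwithin{equation}{section}

\title{Hessian metrics with quadratic inverse:\\
polynomial affine spheres and\\ varieties of minimal codegree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that a hyperbolic affine sphere centred at the origin which is a level
set of a homogeneous polynomial is asymptotic to a symmetric cone. Likewise, a
proper convex cone is symmetric if a negative power of its characteristic
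function is a polynomial. No group action is assumed. Both statements are
deduced from a classification of the complex hypersurfaces with nonzero Hessian,
irreducible or not, which attain Segre's lower bound for the degree: they are the
norm hypersurfaces of the semisimple Jordan algebras. The irreducible case
proves Zak's conjecture on projective varieties of minimal codegree.
\end{abstract}

\tableofcontents

\section*{Introduction}
A {\it hyperbolic affine sphere} with centre $0$ is a convex hypersurface of
$\bR^n$, curved away from the origin, all of whose affine normals pass through
the origin. By the work of Cheng and Yau \cite{CY}, every proper convex cone is
foliated by complete hypersurfaces of this kind. They are obtained from a
Monge--Amp\`ere equation and are seldom explicit. For a symmetric cone they are
level sets of a polynomial \cite{Sa}; for the cone of positive definite matrices
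this is the determinant. In general, the level sets of a homogeneous polynomial
$P$ of degree $k$ are affine spheres with centre $0$, possibly of indefinite
signature, if and only if
\begin{equation}\label{hessEqu}
\det\partial^2P=c\,P^{\,n(k-2)/k},\qquad c\neq 0 .
\end{equation}
This equation has many solutions. Fox \cite{F2} obtains them from prehomogeneous
vector spaces. The Clifford quartics of Kogiso and Sato \cite{KS}, which answer a
question of Etingof, Kazhdan and Polishchuk \cite{EKP} in the negative, provide
solutions whose level sets are not homogeneous. We shall determine all solutions
with a convex level set by reducing this problem to an extremal problem of
projective geometry.

Section 1 is devoted to the extremal problem. Let $X\subset\bP^{n-1}$ be an
irreducible complex variety of dimension $r$ whose dual variety is a hypersurface
$\{P=0\}$. The degree $k$ of this hypersurface is the {\it codegree} of $X$.
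Segre \cite{Se} showed that $P^{\,n-r-2}$ divides $\det\partial^2P$. If this
determinant is not identically zero, it follows that
\begin{equation}\label{segreEqu}
k\ \ge\ \frac{2n}{r+2}.
\end{equation}
Zak \cite{Z2} conjectured that equality holds only for the smooth quadrics, the
Veronese varieties $v_2(\bP^{k-1})$, the Segre varieties
$\bP^{k-1}\times\bP^{k-1}$, the Grassmannians $Gr(2,2k)$ and the Cayley plane.
The latest discussion of the conjecture known to us is by Fu and Liu \cite{FL},
who treat it as an open problem. For smooth varieties of codegree three it
follows from Zak's classification \cite{Z1}. Cubic forms with polynomial
multiplicative Legendre transform were classified, again in terms of Jordan
algebras, in \cite{EKP,CS}.

We prove the conjecture in all degrees and dimensions, without any smoothness
assumption, see Corollary \ref{zakCor}. For the study of convex cones we have to
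admit reducible polynomials, so we work with the following notion.
\begin{Def}\label{extDef}
Let $P=\prod P_i^{m_i}$ be a nonconstant homogeneous polynomial on $\bC^n$, where
the $P_i$ are pairwise nonproportional and irreducible of degree $k_i$. Let $r_i$
be the dimension of the dual variety of $\{P_i=0\}$, with $r_i=0$ if $P_i$ is
linear. We call $P$ {\sf nondegenerate} if $\det\partial^2\log P\not\equiv0$, and
{\sf extremal} if, in addition,
\[ \sum_i k_i(r_i+2)=2n. \]
\end{Def}
Theorem \ref{mainThm} states that the extremal polynomials are the products of
powers of the generic norms of the simple ideals of a semisimple Jordan algebra.
The main step is to show that the inverse of the Hessian metric
$g=-\partial^2\log P$ of an extremal polynomial has no poles, so that it is a
quadratic polynomial. The passage from a quadratic inverse to a Jordan algebra is
in the spirit of Koecher \cite{K}. In the positive definite case it underlies
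Casalis' characterisation \cite{Ca} of the Wishart families.

One consequence is a characterisation of the determinant, see Corollary
\ref{detCor}. It complements the theorem of Landsberg, Manivel and Ressayre
\cite{LMR} that the orbit closure of the determinant is an irreducible component
of the variety of forms with small dual. Corollary \ref{rankCor} gives a version
of the classification in which the Hessian is allowed to vanish.

In Section 2 we show that convexity forces extremality. This leads to three
characterisations of symmetric cones among all proper convex cones, see Theorem
\ref{coneThm}, and to the classification of the solutions of (\ref{hessEqu})
which have Lorentzian Hessian at one point, see Theorem \ref{localThm}. Earlier
characterisations of the same affine spheres assume that the cubic form is
parallel for the Levi-Civita connection of the Blaschke metric \cite{HLV}.

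\section{Hessian metrics of polynomials and Jordan algebras}
Let $V$ be a complex vector space of dimension $n$ and $P$ a homogeneous
polynomial of degree $k\ge1$ on $V$. On $\{P\ne0\}$ we consider the symmetric
tensor field
\[ g=-\partial^2\log P=-\frac{\partial^2P}{P}+\frac{dP\otimes dP}{P^2}, \]
and we regard $g_x$ also as a linear map $V\to V^*$. Euler's identity gives
\begin{equation}\label{eulerEqu}
g_x\,x=\frac{dP_x}{P(x)},\qquad
(k-1)\det g=(-1)^{n+1}P^{-n}\det\partial^2P .
\end{equation}
For $k\ge2$, nondegeneracy therefore means that $\det\partial^2P\not\equiv0$.

We shall use the following standard facts \cite{J,FK} about a finite-dimensional
complex Jordan algebra with unit $e$. Write $L_x$ for the multiplication by $x$.
\begin{itemize}
\item An element $x$ is invertible if and only if the operator $2L_x^2-L_{x^2}$
is invertible. If $z$ is nilpotent, then $e+z$ is invertible.
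\item If the algebra has no nonzero ideal consisting of nilpotent elements, then
it is {\sf semisimple}, that is, a direct sum of simple ideals.
\item The noninvertible elements of a simple algebra are the zeros of an
irreducible polynomial $N$, the {\sf generic norm}. With respect to the trace
form, $-\partial^2\log N=(2L_x^2-L_{x^2})^{-1}$.
\end{itemize}

\begin{Ex}\label{jordanEx}
The following table lists the simple complex Jordan algebras, the degree $k$ of
the generic norm, the dual variety $X$ of the norm hypersurface and the dimension
$r$ of $X$.
\begin{center}\rm
\begin{tabular}{lcclc}
underlying space & $n$ & degree & $X$ & $r$\\ \hline
$\bC$ & $1$ & $1$ & point & $0$\\
quadratic space & $n\ge3$ & $2$ & smooth quadric & $n-2$\\
symmetric $k\times k$ matrices & $k(k+1)/2$ & $k$ & $v_2(\bP^{k-1})$ & $k-1$\\
all $k\times k$ matrices & $k^2$ & $k$ & $\bP^{k-1}\times\bP^{k-1}$ & $2k-2$\\
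skew $2k\times2k$ matrices & $k(2k-1)$ & $k$ & $Gr(2,2k)$ & $4k-4$\\
Albert algebra & $27$ & $3$ & Cayley plane & $16$
\end{tabular}
\end{center}
In each row $k(r+2)=2n$. Let $V=\bigoplus V_i$ be a sum of simple algebras with
generic norms $N_i$, and let $m_i\ge1$. For $P=\prod N_i^{m_i}$ the tensor $g$ is
the direct sum of the nondegenerate tensors $-m_i\partial^2\log N_i$. Hence $P$
is extremal.
\end{Ex}

\begin{Prop}\label{jordanProp}
Suppose that $P$ is nondegenerate and that $Q(x)=g_x^{-1}$ is a polynomial in
$x$. Let $P(e)\neq0$ and identify $V^*$ with $V$ by means of $g_e$. Then
\[ uv=\tfrac12(\partial_uQ)(e)\,v \]
is a semisimple Jordan algebra structure on $V$ with unit $e$. The operators
$L_x$ are self-adjoint for $g_e$, and $Q(x)=2L_x^2-L_{x^2}$. An element $x$ is
invertible if and only if $P(x)\ne0$.
\end{Prop}

\pf The identity $g_xQ(x)=\mathrm{Id}$ holds wherever $P(x)\ne0$. In particular
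$g_e$ is nondegenerate. After the identification, $Q(e)=\mathrm{Id}$ and every
$Q(x)$ is self-adjoint. As $Q$ is homogeneous of degree two, there is a symmetric
bilinear map $Q(x,y)$ with $Q(x,x)=Q(x)$. Then $L_u=Q(e,u)$ is self-adjoint and
$L_e=\mathrm{Id}$.

The vector fields $X_a(x)=Q(x)a$ are the gradients of the linear functions with
respect to the Hessian metric $g$. Such gradients commute
\cite[Proposition 1]{AC}: the expression
$\partial_{X_a}X_b=-Q\,(\partial g)(X_a,X_b,\cdot)$ is symmetric in $a$ and $b$,
because $\partial g$ is a symmetric tensor. In our notation this reads
\begin{equation}\label{commEqu}
Q(x,Q(x)a)\,b=Q(x,Q(x)b)\,a .
\end{equation}
For $x=e$ we get $ab=ba$. For $b=e$ we get
\begin{equation}\label{beEqu}
Q(x,Q(x)a)\,e=Q(x,Q(x)e)\,a .
\end{equation}
Differentiating (\ref{beEqu}) at $x=e$ in the direction $u$ gives
$Q(u,a)e+2ua=3ua$, that is, $Q(u,a)e=ua$. With this, (\ref{beEqu}) becomes
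\begin{equation}\label{LQEqu}
L_xQ(x)=Q(x,x^2).
\end{equation}
Replace $x$ by $x+te$ in (\ref{LQEqu}) and compare the coefficients of $t$. The
result is $Q(x)+2L_x^2=L_{x^2}+2Q(x)$, so $Q(x)=2L_x^2-L_{x^2}$. The three
operators in (\ref{LQEqu}) are self-adjoint, so $L_x$ commutes with $Q(x)$.
Therefore $[L_x,L_{x^2}]=0$, which is the Jordan identity.

If $P(x)\ne0$, then $Q(x)$ is invertible, and hence so is $x$. Conversely, by
(\ref{eulerEqu}) we have $dP/P=Q(x)^{-1}x$, so $dP/P$ is holomorphic near every
invertible element. Since $dP/P$ has a pole along each component of $\{P=0\}$,
the polynomial $P$ does not vanish at such an element.

It remains to prove semisimplicity. If $z$ is nilpotent, the polynomial
$t\mapsto P(e+tz)$ has no complex zero. It is thus constant, and
$g_e(e,z)=dP_e(z)/P(e)=0$. If $z$ lies in an ideal of nilpotent elements, we
obtain $g_e(y,z)=g_e(e,yz)=0$ for all $y$, whence $z=0$. \qed

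Next we examine $g$ near the zeros of $P$, in the notation of Definition
\ref{extDef}. The first assertion of the following lemma is a form of Segre's
divisibility theorem.

\begin{Lem}\label{poleLem}
Let $p$ be a general point of the hypersurface $D=\{P_i=0\}$. Then
$P_i^{\,r_i+2}\det g$ is holomorphic near $p$. If this function does not vanish
at $p$, then $g^{-1}$ is holomorphic near $p$.
\end{Lem}

\pf Put $t=P_i$, $m=m_i$ and $r=r_i$. We may assume that $dt_p\ne0$ and that no
other factor of $P$ vanishes at $p$. Then
\[ g=m\,\frac{dt\otimes dt}{t^2}-m\,\frac{\partial^2t}{t}+h, \]
where $h$ is holomorphic near $p$. The restriction of $\partial^2t$ to $\ker dt$
represents the differential of the Gauss map $D\ni x\mapsto[dt_x]$. So we may
also assume that it has rank $r$ at all points of $D$ near $p$.

Choose a holomorphic frame $e_0,\dots,e_{n-1}$ on a neighbourhood of $p$ in $V$
such that $dt(e_0)\equiv1$, $dt(e_j)\equiv0$ for $j\ge1$, and such that along $D$
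the fields $e_j$ with $j>r$ span the kernel of $\partial^2t|_{\ker dt}$. Then
$\partial^2t(e_j,e_l)=O(t)$ for $j\ge1$ and $l>r$. At a point outside $D$ choose
a square root of $t$ and set
\[ f_0=te_0,\qquad f_j=\sqrt t\,e_j\ \ (1\le j\le r),\qquad f_j=e_j\ \ (j>r). \]
With respect to these three groups of vectors, the matrix $G=(g(f_j,f_l))$ has
the block form
\[ G=\begin{pmatrix}
m+O(t)&O(\sqrt t)&O(1)\\
O(\sqrt t)&O(1)&O(\sqrt t)\\
O(1)&O(\sqrt t)&O(1)
\end{pmatrix}. \]
In particular $G$ is bounded near $p$. Moreover
\[ \det G=\det(e_0,\dots,e_{n-1})^2\,t^{r+2}\det g . \]
Thus $t^{r+2}\det g$ is bounded, hence holomorphic by Riemann's extension
theorem. If it is nonzero at $p$, then $G^{-1}$ is bounded near $p$ as well. So
$g^{-1}=\sum(G^{-1})^{jl}f_j\otimes f_l$ is bounded, hence holomorphic. \qed

\begin{Th}\label{mainThm}
Every nondegenerate homogeneous polynomial $P=\prod P_i^{m_i}$ on $V$ satisfies
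$\sum k_i(r_i+2)\ge2n$. Moreover, the following are equivalent:
\begin{itemize}
\item[(i)] $P$ is extremal.
\item[(ii)] $g^{-1}$ is a polynomial.
\item[(iii)] $V$ carries the structure of a semisimple Jordan algebra such that
the $P_i$ are, up to constant factors, the generic norms of its simple ideals.
\end{itemize}
\end{Th}

\pf By Lemma \ref{poleLem}, the rational function
\[ R=\det g\cdot\prod_iP_i^{\,r_i+2} \]
has no pole along any hypersurface. It is therefore a nonzero polynomial. Its
degree is $\sum k_i(r_i+2)-2n$, which proves the inequality.

Assume (i). Then $R$ is a nonzero constant. Hence $g^{-1}$ is holomorphic on
$\{P\ne0\}$ and, by Lemma \ref{poleLem}, at the general point of each component
of $\{P=0\}$. A rational function with these properties is a polynomial. This
proves (ii).

Assume (ii). By Proposition \ref{jordanProp}, $\{P=0\}$ is the set of
noninvertible elements of a semisimple Jordan algebra. The irreducible components
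of this set are defined by the generic norms of the simple ideals, and (iii)
follows. Finally, (iii) implies (i) by Example \ref{jordanEx}. \qed

\begin{Cor}[Zak's conjecture]\label{zakCor}
Let $X\subset\bP^{n-1}$ be an irreducible complex variety of dimension $r$ whose
dual is a hypersurface of degree $k\ge2$ with Hessian determinant not identically
zero. Then $k=2n/(r+2)$ if and only if $X$ is a smooth quadric hypersurface or is
projectively equivalent to one of the varieties
\[ v_2(\bP^{k-1})\subset\bP^{k(k+1)/2-1},\qquad
\bP^{k-1}\times\bP^{k-1}\subset\bP^{k^2-1},\qquad
Gr(2,2k)\subset\bP^{k(2k-1)-1}, \]
or, for $k=3$, to the Cayley plane in $\bP^{26}$.
\end{Cor}

\pf By biduality, $X$ is the dual variety of $\{P=0\}$ for an irreducible
polynomial $P$ of degree $k$. Apply Theorem \ref{mainThm} and Example
\ref{jordanEx}. \qed

\begin{Cor}\label{detCor}
Let $P$ be an irreducible form of degree $k\ge2$ in $k^2$ complex variables with
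$\det\partial^2P\not\equiv0$. If the dual variety of $\{P=0\}$ has dimension at
most $2k-2$, then $P$ is the determinant of a $k\times k$ matrix in suitable
linear coordinates.
\end{Cor}

\pf By Theorem \ref{mainThm}, $P$ is extremal. Up to isomorphism, the algebra of
all $k\times k$ matrices is the only one in Example \ref{jordanEx} with degree
$k$ and dimension $k^2$. \qed

\noindent{\bf Remark:} The hypothesis on the Hessian in Corollary \ref{zakCor} is
necessary. Consider the cubic $y^{\top}Ay$, where $y\in\bC^3$ and $A$ is a
variable symmetric $3\times3$ matrix. Its dual variety is the closure of the set
of points $[y\otimes y:w]$ with $w^{\top}y=0$. Here $n=9$ and $r=4$, so equality
holds in (\ref{segreEqu}), but the Hessian determinant vanishes. The hypothesis
can be removed if $n$ is replaced by the rank of the Hessian.

\begin{Cor}\label{rankCor}
Let $P$ be an irreducible form of degree $k\ge2$ on $V$ which cannot be written
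in fewer than $n$ linear coordinates. Let $r$ be the dimension of the dual
variety of $\{P=0\}$ and $\rho$ the generic rank of $\partial^2P$. Then
$k(r+2)\ge2\rho$. Equality holds if and only if $P$ is a multiple of the generic
norm of a simple Jordan algebra structure on $V$.
\end{Cor}

\pf The dual variety $X$ spans $\bP(V^*)$, and $r\ge1$. At a general zero $p$ of
$P$, the vector $p$ is isotropic for $\partial^2P$, with orthogonal complement
$\ker dP_p$. The form has rank $r$ on this hyperplane and thus rank $r+2$ on $V$.
Hence $\rho\ge r+2\ge3$.

Let $W\subset V$ be a general subspace of dimension $\rho$. The restriction
$P|_W$ is irreducible by Bertini's theorem. It is also nondegenerate. Indeed,
this is an open condition on $W$, and it holds if $W$ contains a general point
$x$ and is complementary to the kernel of $\partial^2P(x)$. Such a subspace
exists because $\partial^2P(x)(x,x)\neq0$.

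Since $\rho-1\ge r+1$, the general projection $\pi:X\to\bP(W^*)$ is finite and
birational onto its image. This image contains the dual variety $X_W$ of
$\{P|_W=0\}$. By Theorem \ref{mainThm},
\[ k(r+2)\ge k(\dim X_W+2)\ge2\rho. \]
If equality holds, then $\pi(X)=X_W$ is one of the varieties of Corollary
\ref{zakCor}. These are smooth and linearly normal. So $\pi:X\to X_W$ is an
isomorphism by Zariski's main theorem, and
\[ n\le h^0(X,\mathcal O(1))=h^0(X_W,\mathcal O(1))=\rho. \]
Thus $\rho=n$ and Theorem \ref{mainThm} applies. The converse is contained in
Example \ref{jordanEx}. \qed

\section{Convex cones and polynomial affine spheres}
In this section $V=\bR^n$ with $n\ge2$, and $\Omega\subset V$ is a {\sf proper
convex cone}, that is, a nonempty open convex cone containing no line. The open
dual cone $\Omega^*$ consists of the linear forms which are positive on
$\overline\Omega\setminus\{0\}$. The {\sf characteristic function} of $\Omega$ is
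\[ \varphi(x)=\int_{\Omega^*}e^{-\zeta(x)}\,d\zeta . \]
Let $F$ be a smooth function on $\Omega$ with $F(tx)=F(x)-n\log t$. Its level
sets are the complete hyperbolic affine spheres asymptotic to $\partial\Omega$ if
and only if
\begin{equation}\label{maEqu}
\partial^2F>0,\qquad \det\partial^2F=c\,e^{2F},\qquad
F\to+\infty\ \mbox{ at }\partial\Omega
\end{equation}
for some constant $c>0$, see \cite{CY,Sa,F1}.

A proper convex cone is {\sf symmetric} if it is homogeneous and self-dual. By
the Koecher--Vinberg theorem \cite{FK}, the symmetric cones are exactly the
connected components of the unit in the sets of invertible elements of the
Euclidean Jordan algebras. The latter are the real unital Jordan algebras with a
scalar product for which all operators $L_x$ are self-adjoint.

We compare $F$ and $\varphi$ with the volumes of the caps
$C_\eta=\{y\in\Omega\,|\,\eta(y)<1\}$, where $\eta\in\Omega^*$. For $x\in\Omega$
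put
\[ w(x)=\inf\{\vol C_\eta\,|\,\eta\in\Omega^*,\ \eta(x)<1\}. \]

\begin{Lem}\label{capLem}
There is a constant $A$ such that $1/\varphi\le Aw$ on $\Omega$. If $F$ is as
above and satisfies {\rm(\ref{maEqu})}, then also $e^{-F}\le A'w$ for some
constant $A'$.
\end{Lem}

\pf Fix $\eta\in\Omega^*$ and $x\in C_\eta$, and let
\[ Z=\{\zeta\in V^*\,|\,\ |\zeta-\eta|\le\tfrac12\ \mbox{on }C_\eta\}. \]
By homogeneity, every $\zeta\in Z$ satisfies
$\frac12\eta\le\zeta\le\frac32\eta$ on $\Omega$. The product
$\vol Z\cdot\vol C_\eta$ does not depend on the choice of linear coordinates. By
John's theorem we may compute it in coordinates in which $C_\eta$ contains a ball
of radius $1$ and has diameter at most $2n$. As $0\in\overline{C_\eta}$, the set
$Z$ then contains a ball of radius $1/(4n)$. Hence
\begin{equation}\label{prodEqu}
\vol Z\cdot\vol C_\eta\ge c_n>0,
\end{equation}
where $c_n$ depends only on $n$. Since $\varphi(x)\ge e^{-3/2}\vol Z$, the first
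assertion follows.

For $\zeta\in Z$ the function $F+\zeta$ tends to $+\infty$ at $\partial\Omega$
and at infinity, so it attains its minimum at some $y\in\Omega$. There
$dF_y=-\zeta$, and consequently $\zeta(y)=n$ and $\eta(y)\le2n$. Furthermore
\[ F(y)\le F(x)+\zeta(x)-n\le F(x). \]
So $-Z$ is contained in the image under $dF$ of the set
$\{\eta\le2n,\ F\le F(x)\}$. By (\ref{maEqu}),
\[ \vol Z\le c\,e^{2F(x)}(2n)^n\vol C_\eta . \]
Together with (\ref{prodEqu}) this proves the second assertion. \qed

\begin{Lem}\label{bdryLem}
Let $p\in\partial\Omega\setminus\{0\}$. Then $w(x)\to0$ as $x\to p$. Suppose that
$\partial\Omega$ is smooth near $p$ and that its second fundamental form at $p$
has rank $r$. If $\nu$ is a transversal vector at $p$ pointing into $\Omega$,
then
\[ w(p+\varepsilon\nu)=O(\varepsilon^{1+r/2})\qquad\mbox{as }
\varepsilon\searrow0. \]
\end{Lem}

\pf Choose a linear form $\ell$ which is positive on $\Omega$ and vanishes at
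$p$, and a form $\eta_0\in\Omega^*$ with $\eta_0(p)=1/4$. Put
$\eta=\eta_0+\ell/(4\varepsilon)$. Then
\[ C_\eta\subset E_\varepsilon=\{y\in C_{\eta_0}\,|\,\ell(y)<4\varepsilon\}. \]
The cap $C_\eta$ contains all points of $\Omega$ sufficiently close to $p$, and
$\vol E_\varepsilon\to0$. This proves the first assertion.

In the smooth case normalise $\ell(\nu)=1$. Then $p+\varepsilon\nu\in C_\eta$ for
small $\varepsilon$, so it suffices to estimate $\vol E_\varepsilon$. There are
affine coordinates $(u,v,\ell)\in\bR^r\times\bR^{n-r-1}\times\bR$ centred at $p$
and a box $U$ around $p$ such that $\Omega\cap U=\{\ell>f(u,v)\}$, where $f\ge0$
and $\partial_u^2f\ge\delta\,\mathrm{Id}$ with $\delta>0$. Since $C_{\eta_0}$ is
bounded and $\Omega$ is convex, a homothety with centre $p$ and ratio independent
of $\varepsilon$ maps $E_\varepsilon$ into $U\cap\{f<\ell<4\varepsilon\}$. If
$f(u,v)$ and $f(u',v)$ are both less than $4\varepsilon$, then
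\[ 0\le f\big(\tfrac{u+u'}2,v\big)\le4\varepsilon-\tfrac\delta8|u-u'|^2 . \]
Thus, for each $v$, the admissible values of $u$ form a set of diameter
$O(\sqrt\varepsilon)$. The estimate follows from Fubini's theorem. \qed

\begin{Th}\label{coneThm}
For a proper convex cone $\Omega\subset\bR^n$ the following are equivalent:
\begin{itemize}
\item[(i)] $\Omega$ is symmetric.
\item[(ii)] A complete hyperbolic affine sphere asymptotic to $\partial\Omega$ is
contained in the level set $\{P=1\}$ of a nonconstant homogeneous polynomial $P$.
\item[(iii)] For some $s>0$ the function $P=\varphi^{-s}$ is a polynomial.
\item[(iv)] There is a homogeneous polynomial $P$ of degree $k\ge1$ which is
positive on $\Omega$ and such that $P^{n/k}/w$ is bounded on $\Omega$.
\end{itemize}
Any polynomial $P$ of degree $k$ as in (ii), (iii) or (iv) satisfies
\begin{equation}\label{normEqu}
P^{n/k}=\mathrm{const}\cdot\prod_iN_i^{\,n_i/k_i}\qquad\mbox{on }\Omega .
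\end{equation}
Here $N_i$, $n_i$ and $k_i$ are the generic norms, dimensions and ranks of the
simple ideals of a Euclidean Jordan algebra associated with $\Omega$.
\end{Th}

\pf If $\Omega$ is symmetric, then $\varphi^{-2}$ is a multiple of
$\det(2L_x^2-L_{x^2})$, see \cite{FK}, and the level sets of $\varphi$ are affine
spheres, see \cite{Sa}. So (i) implies (ii) and (iii). In case (ii) the function
$F=-\frac nk\log P$ satisfies (\ref{maEqu}). In case (iii) we have
$P^{n/k}=1/\varphi$. In both cases $P$ satisfies (iv) by Lemma \ref{capLem}.

Now assume (iv). By Lemma \ref{bdryLem}, $P$ vanishes on $\partial\Omega$. Hence
$\Omega$ is a connected component of $\{P\ne0\}$, and $\partial\Omega$ is a
semialgebraic set of pure dimension $n-1$. Let $P_1,\dots,P_q$ be the distinct
real irreducible factors of $P$ whose zero sets meet $\partial\Omega$ in
dimension $n-1$. We choose them positive on $\Omega$ and denote their degrees by
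$k_i$ and their multiplicities in $P$ by $m_i$. Each $P_i$ is irreducible over
$\bC$; otherwise its real zeros would be common zeros of two distinct conjugate
factors and would form a set of dimension at most $n-2$. Consequently
$\partial\Omega\cap\{P_i=0\}$ is Zariski dense in the complex hypersurface
$\{P_i=0\}$. Let $r_i$ be the dimension of the dual variety of this hypersurface.
We claim that
\[ B=P_1\cdots P_q \]
is extremal.

The polynomial $B$ vanishes on a dense subset of $\partial\Omega$, hence on all
of $\partial\Omega$. For every $\zeta\in\Omega^*$, the function $Be^{-\zeta}$
therefore attains its maximum over $\overline\Omega$ at a point of $\Omega$. At
such a point
\begin{equation}\label{maxEqu}
d\log B=\zeta\qquad\mbox{and}\qquad g:=-\partial^2\log B\ge0 .
\end{equation}
So the image of $d\log B$ contains an open set, and $B$ is nondegenerate by
Sard's theorem. Theorem \ref{mainThm} gives $\sum k_i(r_i+2)\ge2n$.

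To obtain the opposite inequality, fix $i$. By Zariski density there is a point
$p\in\partial\Omega\setminus\{0\}$ at which $P_i=0$ and $dP_i\ne0$, no other
irreducible factor of $P$ vanishes, and $\partial^2P_i$ has rank $r_i$ on
$\ker dP_i$. Near $p$ the cone $\Omega$ is given by $P_i>0$. For an inward
transversal vector $\nu$, the value $P(p+\varepsilon\nu)$ has exact order
$\varepsilon^{m_i}$. Hence (iv) and Lemma \ref{bdryLem} yield
\begin{equation}\label{multEqu}
\frac{n\,m_i}{k}\ge1+\frac{r_i}2 .
\end{equation}
It follows that
\begin{equation}\label{chainEqu}
2n\le\sum_{i=1}^qk_i(r_i+2)\le\frac{2n}k\sum_{i=1}^qk_im_i\le2n,
\end{equation}
and the claim is proved.

By Theorem \ref{mainThm}, $g^{-1}$ is a polynomial, and it has real coefficients.
Apply Proposition \ref{jordanProp} to $B$ and to a point $e\in\Omega$ as in
(\ref{maxEqu}). The product is real, and the form $g_e$ is positive semidefinite
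and nondegenerate. So $\bR^n$ becomes a Euclidean Jordan algebra whose set of
invertible elements is $\{B\ne0\}$. The component of $e$ in this set is $\Omega$,
which is therefore symmetric.

The $P_i$ are multiples of the generic norms $N_i$, because a simple Euclidean
Jordan algebra has simple complexification \cite{FK}. Equality in
(\ref{chainEqu}) shows that $P$ has no further factors and that (\ref{multEqu})
is an equality for each $i$. Since $1+r_i/2=n_i/k_i$ by Example \ref{jordanEx},
we obtain (\ref{normEqu}). \qed

For solutions of (\ref{hessEqu}), convexity at a single point is sufficient.

\begin{Th}\label{localThm}
Let $P$ be a homogeneous polynomial of degree $k\ge2$ on $\bR^n$ with $P(x_0)>0$.
Suppose that {\rm(\ref{hessEqu})} holds near $x_0$ and that $\partial^2P(x_0)$
has one positive and $n-1$ negative eigenvalues. Then the connected component
$\Omega$ of $x_0$ in $\{P>0\}$ is a symmetric cone, and $P$ is given by
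{\rm(\ref{normEqu})}.
\end{Th}

\pf Put $F=-\frac nk\log P$. The form $\partial^2P(x_0)$ is positive on $x_0$ and
hence negative definite on the orthogonal complement $\ker dP_{x_0}$. Together
with (\ref{eulerEqu}) this shows that $\partial^2F(x_0)>0$. By analyticity,
(\ref{hessEqu}) holds on all of $\Omega$, and by (\ref{eulerEqu}) it says that
$\det\partial^2F$ is a nonzero constant multiple of $e^{2F}$. So $\partial^2F$ is
nondegenerate, and therefore positive definite, throughout $\Omega$. Clearly
$F\to+\infty$ at $\partial\Omega$.

On a segment contained in $\Omega$, the function $F$ is bounded above by the
larger of its values at the endpoints. It follows that the pairs of points joined
by such a segment form an open and closed subset of $\Omega\times\Omega$. Thus
$\Omega$ is convex. On a line contained in $\Omega$, the polynomial $P$ would
either be constant or tend to $+\infty$ in both directions. Both possibilities
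contradict the strict convexity of $F$. Hence $\Omega$ is a proper convex cone,
$F$ satisfies (\ref{maEqu}), and Theorem \ref{coneThm} applies. \qed

\end{document}
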